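\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\def\NN{\mathbb{N}}
\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\TT{\mathbb{T}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\wt{\widetilde}
\def\ann{\operatorname{ann}}
\def\dist{\operatorname{dist}}
\begin{document}
\title[Rigidity of wandering domains]{A multiply connected wandering
domain determines the entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that two transcendental entire functions with a common
multiply connected Fatou component are, up to rotations of finite
order, iterates of one entire function. In particular, we find all
pairs of transcendental entire functions with the same Julia set $J$
when $J\cup\{\infty\}$ is disconnected. Nothing is assumed about the
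growth, the singular values or the other Fatou components.
\end{abstract}
\maketitle

\section{Introduction and results}\label{intro}
Let $f$ be a transcendental entire function, with iterates $f^n$,
Fatou set $F(f)$ and Julia set $J(f)$; see~\cite{Ber93} for the basic
theory. Baker~\cite{Bak76,Bak84} showed that $F(f)$ may have multiply
connected components and that they are always wandering domains.
They are present precisely when $J(f)\cup\{\infty\}$ is
disconnected~\cite{Kis98}. The class of such functions is large. It
contains the doubly connected examples of Kisaka and
Shishikura~\cite{Kis08}, Bishop's Julia set of dimension
one~\cite{Bis18}, and Bergweiler's example~\cite{Ber11}, in which
the fast escaping set $A(f)$ also contains simply connected wandering
domains.

The set $A(f)$ was introduced by Bergweiler and
Hinkkanen~\cite{Ber99} in order to deduce from a functional equation,
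such as $f\circ g=g\circ f$, that two Julia sets coincide; see
also~\cite{Ben16}. We are concerned with the opposite direction:
to what extent can a function be recovered from its Julia set? For
polynomials this problem was studied by Baker and
Eremenko~\cite{Bak87} and Beardon~\cite{Bea92}. Schmidt and
Steinmetz~\cite{Sch95} proved that polynomials with the same Julia
set, other than a circle or a segment, are iterates of one polynomial
up to symmetries of that set. Pakovich~\cite{Pak08} extended this to
other invariant compact sets, and Levin and Przytycki~\cite{Lev97}
considered rational functions. These results rest on the degree and on
objects such as the Green function, the polynomials of least deviation
or the measure of maximal entropy. For transcendental functions,
Euclidean symmetries of Julia sets were studied by
Kisaka~\cite{Kis99}, but no analogue of the theorem of Schmidt and
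Steinmetz seems to have been published.

We obtain this analogue for all functions with a multiply connected
wandering domain, and we show that one such domain already determines
the function. We call two transcendental entire functions $f$ and $g$
{\em related} if, after conjugating both by the same translation, we
have
\begin{equation}\label{related}
f=\omega_1\, h^m,\qquad g=\omega_2\, h^n,\qquad h(z)=z^r\psi(z^s),
\end{equation}
where $\psi$ is entire, $m,n,s\geq1$ and $r\geq 0$ are integers, and
$\omega_1,\omega_2$ are $s$-th roots of unity. For $s=1$ this says
that $f$ and $g$ are iterates of one function. Related functions have
the same Fatou set.

\begin{thm}\label{thm1}
Let $f$ and $g$ be transcendental entire functions. If some multiply
connected domain is a component of both $F(f)$ and $F(g)$, then $f$
and $g$ are related.
\end{thm}

The two kinds of wandering domains in~\cite{Ber11} differ sharply in
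this respect. Boc Thaler~\cite{Boc21} showed that every bounded Jordan
domain is an escaping wandering domain of one entire function and an
oscillating wandering domain of another. Thus Theorem~\ref{thm1} fails
for simply connected wandering domains.

Let $I(f)$ denote the set of points whose orbits tend to infinity.

\begin{thm}\label{thm2}
Let $f$ and $g$ be transcendental entire functions and suppose that
$J(f)\cup\{\infty\}$ is disconnected. Then the following are
equivalent:
\begin{itemize}
\item[(a)] $f$ and $g$ are related;
\item[(b)] $J(f)=J(g)$;
\item[(c)] $J(f)\cap N=J(g)\cap N\neq\emptyset$ for some open set $N$;
\item[(d)] $g^{-1}(J(f))=J(f)$;
\item[(e)] $I(f)=I(g)$;
\item[(f)] $A(f)=A(g)$.
\end{itemize}
\end{thm}

Some hypothesis on $J(f)$ is needed, since many unrelated functions
have Julia set $\CC$. Both theorems will be deduced from the following
one.

\begin{thm}\label{thm3}
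Let $f$ and $g$ be transcendental entire functions and let
$X\subset\CC$ be a nonempty closed set with $f^{-1}(X)=g^{-1}(X)=X$.
If $X$ is disjoint from some multiply connected component of $F(f)$,
then $f$ and $g$ are related.
\end{thm}

The main step is in \S\ref{circle}. There we show that the deck
transformations of two proper maps which respect a multiply connected
wandering domain commute on its outer boundary. The difficulty is that
this boundary may have harmonic measure zero~\cite{Ber13}. We overcome
it by showing that the symmetries of the domain near this boundary act
freely on the circle of prime ends. This makes Ritt's
theory~\cite{Rit22} available in \S\ref{factors}. Preliminary results
are collected in \S\ref{lemmas}, and Theorems~\ref{thm3}, \ref{thm1}
and~\ref{thm2} are proved in \S\ref{proof3}, \S\ref{proof1} and
\S\ref{proof2}.

\section{Preliminary lemmas}\label{lemmas}
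Throughout, $f$ is a transcendental entire function, $U$ is a multiply
connected component of $F(f)$, and $U_n:=f^n(U)$. The {\em holes} of a
bounded domain $V$ are its bounded complementary components, and
$\wt V$ is the simply connected domain obtained by adding them to~$V$.
We write $\DD$ for the unit disk, $\TT$ for the unit circle,
$D(a,r)$ for the disk with center $a$ and radius~$r$, and
$\ann(s,t):=\{z:s<|z|<t\}$. An entire function $W$ is a {\em right
factor} of $P$ if $P=q\circ W$ with an entire function~$q$.

By Baker's theorem~\cite[Theorem~3.1]{Bak84}, the $U_n$ are bounded
multiply connected components of $F(f)$, we have
$\dist(0,U_n)\to\infty$, and for large $n$ the domains $\wt U_n$
increase and exhaust~$\CC$. We need the following results of
Bergweiler, Rippon and Stallard, and of Pakovich.

\begin{lemma}\label{BRS}
\cite[Theorems 1.1--1.3]{Ber13}
\begin{itemize}
\item[(a)] For $z_0\in U$ the limit
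$\lim_{n\to\infty}\log|f^n(z)|/\log|f^n(z_0)|$ exists and is a
nonconstant harmonic function of $z\in U$.
\item[(b)] For large $n$ there are annuli $\ann(s_n,t_n)\subset U_n$
such that $t_n/s_n\to\infty$, the circle $\{|z|=t_n\}$ is not
contained in $U_n$, and every compact set $C\subset U$ satisfies
$f^n(C)\subset\ann(s_n,t_n)$ for large~$n$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{Pak}
\cite[Theorem 1]{Pak08}
Let $p_1,p_2$ be nonconstant polynomials with
$p_1^{-1}(K_1)=p_2^{-1}(K_2)$ for infinite compact sets $K_1,K_2$.
Then $p_j=r_j\circ w$ with polynomials $w,r_1,r_2$, where the degrees
of $r_1$ and $r_2$ are coprime. Moreover, after composing $r_1$ and
$r_2$ on the left with affine maps, either both are Chebyshev
polynomials, or one is $z^a$ and the other is $z^c\psi(z^a)$, where
$\psi$ is a polynomial, $a\geq1$ and $\gcd(a,c)=1$.
\end{lemma}

We say that a nonconstant entire function $P$ {\em respects} a bounded
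domain $V$ if
\[
P(\partial\wt V)\cap P(\wt V)=\emptyset
\quad\text{and}\quad
P(\wt V\setminus V)\cap P(V)=\emptyset .
\]
The first condition means that $P:\wt V\to P(\wt V)$ is proper, and
then $P(\wt V)$ is simply connected. If $P$ respects $V$, then so does
every right factor of~$P$.

\begin{lemma}\label{proper}
Let $P$ be a nonconstant entire function, let $X,X'$ be closed sets
with $P^{-1}(X')=X$, and let $V$ be a bounded component of
$\CC\setminus X$. Then $V':=P(V)$ is a component of $\CC\setminus X'$,
we have $P(\wt V)=\wt{V'}$, and $P$ respects~$V$.
\end{lemma}

\begin{proof}
Since $P(\partial V)\subset X'$, the map $P$ takes $V$ properly onto a
component of $\CC\setminus X'$. The argument principle gives
$P(\wt V)\subset\wt{V'}$. Hence the points of $\partial\wt{V'}$, which
lie in $P(\overline V)$, are images of points of $\partial\wt V$. The
set $P(\partial\wt V)$ is connected and disjoint from $V'$, so it lies
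in the unbounded complementary component of~$V'$. Thus
$P:\wt V\to\wt{V'}$ is proper. A component of $P^{-1}(V')\cap\wt V$
other than $V$ would lie in a hole of~$V$. Its image $V'$ would then
be relatively compact in $\wt{V'}$, which is false.
\end{proof}

In particular, all iterates of $f$ respect all~$U_n$. We call an entire
function $P$ {\em locally proper} if there is an increasing sequence
of bounded simply connected domains $D_n$ exhausting $\CC$ such that
each map $P:D_n\to P(D_n)$ is proper. A value is {\em totally
ramified} if all its preimages are critical points.

\begin{lemma}\label{locprop}
A locally proper function $P$ is surjective and has at most one
totally ramified value. If it is transcendental, then it takes every
value infinitely often and has infinitely many critical values.
\end{lemma}

\begin{proof}
The set $P(\CC)=\bigcup P(D_n)$ is simply connected and so equals
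$\CC$ by Picard's theorem. Let $d_n$ be the degree of $P$ on~$D_n$.
Then $P$ has $d_n-1$ critical points in $D_n$, counting multiplicity,
while two totally ramified values would produce at least $d_n$ for
large~$n$. If $P$ is transcendental, then $d_n\to\infty$, so every
value is taken infinitely often. Suppose that all critical values lie
in a disk~$D$. For large $n$ the set $P^{-1}(D)\cap D_n$ is connected
by the Riemann--Hurwitz formula. It is thus a component of $P^{-1}(D)$
which does not depend on~$n$. Hence $(d_n)$ is bounded and $P$ is a
polynomial.
\end{proof}

It follows that the iterates of $f$ have no exceptional point. So every
backward orbit accumulates at all points of $J(f)$, and if an open set
$N$ meets $J(f)$, then $f^n(N)$ contains any given compact set for
large~$n$. Also, since $f^{n-1}(\wt U)=\wt U_{n-1}$,
\begin{equation}\label{critval}
\text{the number of critical values of $f^n|_{\wt U}$ tends to
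infinity with $n$.}
\end{equation}

The next lemma is well known; cf.~\cite{Dom97,Ber00}.

\begin{lemma}\label{small}
Every open set $N$ meeting $J(f)$ contains the closure of $\wt V$ for
some multiply connected component $V$ of $F(f)$ which is mapped onto
$U$ by an iterate of~$f$.
\end{lemma}

\begin{proof}
Let $D$ be a disk which contains $\overline U$ and has no critical
value on its boundary. As $f$ is locally proper, $f^{-1}(D)$ consists
of infinitely many bounded Jordan domains with disjoint closures. By
the Ahlfors islands theorem~\cite{Ber00}, some $f^n$ maps a domain
$D'\subset N$ conformally onto one of them. Any component of
$f^{-n-1}(U)$ in $D'$ has the required properties.
\end{proof}

We write $z\sim z'$ if $f^n(z)=f^n(z')$ for some~$n$. Let $\Omega$ be
the open set of all points having a connected neighborhood $N$ which
carries a nonconstant harmonic function $u$ such that $u(z)=u(z')$
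whenever $z,z'\in N$ and $z\sim z'$.

\begin{lemma}\label{omega}
We have $U\subset\Omega\subset F(f)$. If $P$ is a nonconstant entire
function such that $z\sim z'$ is equivalent to $P(z)\sim P(z')$, then
$P^{-1}(\Omega)=\Omega$.
\end{lemma}

\begin{proof}
Lemma~\ref{BRS}(a) gives $U\subset\Omega$. Let $N$ and $u$ be as in
the definition and suppose that $N$ meets $J(f)$. The equivalence
class of a periodic point of period $k$ contains its backward orbit
under $f^k$ and so accumulates at every point of $J(f)$. Thus $u$ is
constant on $J(f)\cap N$. By Lemma~\ref{small} and the maximum
principle, $u$ is constant on a component of $F(f)$ contained in~$N$,
a contradiction.

If $u$ has the defining property near $P(z)$, then $u\circ P$ has it
near~$z$. Conversely, if $u$ has it near $z$, then $u$ is constant on
the fibers of $P$ there. Hence $u=v\circ P$ near $z$, with a harmonic
function $v$ which has the defining property near $P(z)$.
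\end{proof}

Finally we recall the greatest common right factor; see Eremenko and
Rubel~\cite{Ere96} for a general treatment.

\begin{lemma}\label{gcd}
Let $P_1,P_2$ be nonconstant entire functions, with $P_1$ locally
proper. Then $P_j=q_j\circ W$ with entire functions $W,q_1,q_2$, where
$W(z)=W(z')$ if and only if $(z,z')$ is a non-isolated point of
\[
\{(z,z')\in\CC^2:P_1(z)=P_1(z'),\ P_2(z)=P_2(z')\}.
\]
\end{lemma}

\begin{proof}
Near each $z$ the map $(P_1,P_2)$ parametrizes an irreducible germ
$W(z)$ of a curve in $\CC^2$. Two such germs coincide exactly under
the stated condition. With their normalizations as charts, these germs
form a Riemann surface~$Y$. The map $W:\CC\to Y$ is holomorphic and
onto, and $P_j=q_j\circ W$ with holomorphic functions $q_j$ on~$Y$.
In particular, $Y$ is not compact. If $P_1$ is proper on $D_n$, then
so is $W$, and $W(D_n)$ is simply connected. Hence $Y$ is simply
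connected, and by Liouville's theorem we may identify it with~$\CC$.
\end{proof}

\section{The symmetries of $U$ near its outer boundary}\label{circle}
Let $\varphi:\DD\to\wt U$ be conformal and put
$K:=\varphi^{-1}(\wt U\setminus U)$. This set is closed in $\DD$, and
it has no isolated points since $J(f)$ is perfect. It has interior
points, because $\wt U_n\setminus U_n$ has for large~$n$. Its
components, which we again call holes, are compact and do not separate
the plane. By Zoretti's theorem~\cite{Why42}, every hole is surrounded
by Jordan curves in $\DD\setminus K$ lying arbitrarily close to it,
and every compact subset of $\DD$ is surrounded by a Jordan curve in
$\DD\setminus K$. So a hole which has a point close to $\TT$ lies
entirely close to~$\TT$.

A finite Blaschke product $B$ of degree $d$ restricts to a covering of
$\TT$. Its deck transformations form a cyclic group $\Gamma(B)$ of
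order $d$, consisting of real analytic diffeomorphisms of~$\TT$.

\begin{lemma}\label{finite}
Let $B_1,B_2$ be finite Blaschke products with $B_j^{-1}(B_j(K))=K$.
Then $\Gamma(B_1)$ and $\Gamma(B_2)$ generate a finite group.
\end{lemma}

\begin{proof}
Suppose first that $K$ is compact. Let $u$ and $u_j$ be the harmonic
measures of $\TT$ in $\DD\setminus K$ and $\DD\setminus B_j(K)$. Then
$u=u_j\circ B_j$. The normal derivative of $u$ is therefore the
positive density of a measure on $\TT$ which is invariant under both
groups. Thus they are simultaneously conjugate to finite groups of
rotations, and the assertion follows.

Now suppose that $K$ is not compact. Let $G$ be the group of all
orientation preserving real analytic diffeomorphisms $S$ of $\TT$
whose holomorphic extension satisfies
\[
z\in K\iff S(z)\in K
\]
for all $z\in\DD$ sufficiently close to~$\TT$. It contains
$\Gamma(B_1)$ and $\Gamma(B_2)$. We shall show that no element of $G$
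other than the identity has a fixed point. By H\"older's theorem
(see~\cite[\S6]{Ghy01}), a group of orientation preserving
homeomorphisms of $\TT$ with this property is abelian. This will prove
the lemma.

\smallskip
{\em Step 1. $G$ contains a subgroup $\Gamma$ which is topologically
conjugate to a dense group of rotations.}
For large $n$ let $\varphi_n:\DD\to\wt U_n$ be conformal with
$\varphi_n(0)=0$. The maps $b_n:=\varphi_n^{-1}\circ f^n\circ\varphi$
are finite Blaschke products. The groups $\Gamma(b_n)$ increase, and
they lie in $G$ since $f^n$ respects~$U$. Let $\Gamma$ be their union.
Since $\wt U$ meets $J(f)$ and $f$ has infinitely many zeros, the
number of zeros of $b_n$ in a suitable compact subset of $\DD$ tends
to infinity. Hence
\[
|b_n'(z)|=\sum_{b_n(a)=0}\frac{1-|a|^2}{|z-a|^2}\to\infty
\]
uniformly on $\TT$, so all orbits of $\Gamma$ are dense. Being
abelian, $\Gamma$ preserves a probability measure. This measure has
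full support and no atoms, and it gives the conjugacy.

We use this measure for the lengths of arcs in Step~2. Note also that
$\overline K\cap\TT$ is nonempty and invariant under $\Gamma$, so that
$K$ accumulates at every point of~$\TT$.

From now on we assume that some $S\in G$ other than the identity has a
fixed point.

\smallskip
{\em Step 2. Every open arc contains a subarc whose endpoints $p,q$
are fixed points of some $R\in G$, with $0<R'(p)<1<R'(q)$.}
The map $S$ has finitely many fixed points. Let $I$ be a complementary
arc, running counterclockwise from $\zeta_-$ to $\zeta_+$, where
possibly $\zeta_-=\zeta_+$. Replacing $S$ by $S^{-1}$ if necessary, we
have $S^{\pm k}\to\zeta_\pm$ on $I$ as $k\to\infty$. By the local
theory of attracting and parabolic fixed points, the convergence is
uniform in a complex neighborhood of each point of~$I$. So the
derivatives tend to $0$ locally uniformly on~$I$.

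By Step~1 there are arbitrarily small $\varepsilon>0$ and
$T\in\Gamma$ such that $T(\zeta_+)$ is the point of $I$ at distance
$\varepsilon$ after $\zeta_-$. Then $T^{-1}(\zeta_-)$ is the point of
$I$ at distance $\varepsilon$ before $\zeta_+$. Put $R:=T\circ S^k$.
For large $k$ the map $R$ contracts a given small arc around
$T(\zeta_+)$ into itself, and $R^{-1}=S^{-k}\circ T^{-1}$ contracts a
given small arc around $\zeta_-$ into itself. This yields fixed points
$p$ and $q$ with the required multipliers, at distance less than
$2\varepsilon$. Conjugation by an element of $\Gamma$ moves the short
arc between them into the given arc.

\smallskip
{\em Step 3. The diameter of a hole tends to $0$ as the hole
approaches $\TT$.}
Otherwise there are holes $H_j$ tending to $\TT$ which contain continua
$C_j$ whose diameters lie between a positive constant and $1/2$. We
may assume that the radial projections of all $C_j$ contain a fixed
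open arc. Choose $p,q$ and $R$ for this arc by Step~2. Linearizing $R$
at $p$ and $q$, we find short analytic arcs $\alpha_p,\alpha_q$ in
$\DD$, ending orthogonally at $p$ and $q$, such that $R$ moves points
along $\alpha_p$ towards $p$ and $R^{-1}$ moves points along
$\alpha_q$ towards~$q$. Let $Q$ be the quadrilateral bounded by these
two arcs, the short arc between $p$ and $q$, and an arc of a circle
$|z|=\varrho$ with $\varrho$ close to~$1$. Points of $\overline Q$
close to $\TT$ are mapped into $\overline Q$ by~$R$.

For large $j$ the set $C_j$ contains a continuum
$C\subset\overline Q$ which joins a point $x\in\alpha_p$ to a point
$y\in\alpha_q$. The points $R(x),x,R(y),y$ lie in this cyclic order on
$\partial Q$. Hence $R(C)$ meets~$C$. Thus $R(H_j)$ is a connected
subset of $K$ which meets $H_j$, and so $R(H_j)\subset H_j$. But then
$H_j$ contains the points $R^k(x)$, which tend to $p\in\TT$. This is
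impossible since $H_j$ is a compact subset of~$\DD$.

\smallskip
{\em Step 4. The contradiction.}
Take $R$ and $p$ as in Step~2. Let $\Delta:=\DD\cap D(p,\delta)$, with
$\delta$ so small that for $z\in\Delta$ we have $R(z)\in\DD$ and
$|R(z)-p|<|z-p|$, and that $z\in K$ if and only if $R(z)\in K$. By
Step~3 there is $\delta'<\delta$ such that every hole meeting
$\Delta':=\DD\cap D(p,\delta')$ lies in~$\Delta$.

The set $\Delta'\setminus K$ lies in a single component $\Delta_0$ of
$\Delta\setminus K$. Indeed, if two of its points were separated in
$\Delta$ by $K$, then they would be separated by a component of
$K\cap\Delta$, by the Phragm\'en--Brouwer theorem. This component meets
the segment joining the two points. So it is a hole contained in
$\Delta$, and a hole does not separate~$\Delta$. Since $K$ accumulates
at $p$, Step~3 also gives a Jordan curve
$\gamma\subset\Delta'\setminus K$ which surrounds a hole. Both
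$\gamma$ and $R(\gamma)$ lie in~$\Delta_0$.

Let $s_n,t_n$ be as in Lemma~\ref{BRS}(b), choose $w_n\notin U_n$ with
$|w_n|=t_n$, and put
\[
F_{n,k}:=\frac{1}{w_n}\,f^n\circ\varphi\circ R^k:\Delta\to\CC,
\qquad M(n,k):=\max_{z\in\gamma}|F_{n,k}(z)|.
\]
For large $n$ we have $M(n,0)<1$. If $n$ is fixed and $k\to\infty$,
then $R^k(\gamma)\to p$, so its image under $f^n\circ\varphi$ leaves
every compact subset of $\wt U_n\supset D(0,t_n)$. Thus there is a
least $k=k(n)\geq0$ with $M(n,k+1)\geq 1/2$. The functions
$F_n:=F_{n,k(n)}$ satisfy
\begin{equation}\label{jump}
\max_{\gamma}|F_n|<1
\quad\text{and}\quad
\max_{R(\gamma)}|F_n|\geq\frac12 .
\end{equation}
Hence $|F_n|<1$ inside~$\gamma$. If $z\in K$ lies inside $\gamma$,
then $w_nF_n(z)\notin U_n$, and therefore $|F_n(z)|\leq s_n/t_n$. As
$K$ has no isolated points, Vitali's theorem shows that $F_n\to0$
inside~$\gamma$. On $\Delta_0$ the functions $w_nF_n$ take values in
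$U_n$, so the $F_n$ omit $0$ and $1$ and form a normal family. Since
$\Delta_0$ meets the interior of $\gamma$, we obtain $F_n\to 0$
locally uniformly on $\Delta_0$. This contradicts~\eqref{jump}.
\end{proof}

\section{Common right factors}\label{factors}
We now use conformal welding to pass to polynomials. For Ritt's theory
of finite Blaschke products see also~\cite{Ng13}.

\begin{lemma}\label{local}
Let $P_1,P_2,W,q_1,q_2$ be as in Lemma~\ref{gcd} and suppose that
$P_1$ and $P_2$ respect~$U$. Then the restrictions of $q_1$ and $q_2$
to $W(\wt U)$ are proper maps of coprime degrees, and one of the
following holds for these restrictions:
\begin{itemize}
\item[(a)] both have at most two critical values;
\item[(b)] in suitable conformal coordinates on $W(\wt U)$ and on the
two image domains, one is $z^a$ and the other is $z^c\psi(z^a)$, where
$\psi$ is a polynomial, $\gcd(a,c)=1$, and the domain of definition is
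invariant under $z\mapsto e^{2\pi i/a}z$.
\end{itemize}
\end{lemma}

\begin{proof}
Composing $P_j\circ\varphi$ with a conformal map of $P_j(\wt U)$ onto
$\DD$ gives Blaschke products $B_j$, of degree $d_j$ say, to which
Lemma~\ref{finite} applies. By averaging arc length over the finite
group found there, we obtain a real analytic diffeomorphism $\chi$ of
$\TT$ which conjugates this group to a group of rotations. Then
$\chi(z)^{d_j}=\chi_j(B_j(z))$ with real analytic diffeomorphisms
$\chi_j$ of~$\TT$.

Attach the exterior of the unit disk, including $\infty$, to
$\overline\DD$ by means of $\chi$, $\chi_1$ and $\chi_2$. This gives
three Riemann spheres, which we uniformize keeping $\infty$ fixed. The
map equal to $B_j$ on $\overline\DD$ and to $z^{d_j}$ on the exterior
becomes a polynomial~$p_j$. Thus there are conformal maps
$\iota,\iota_1,\iota_2$ of $\DD$ onto Jordan domains such that
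\[
p_j\circ\iota=\iota_j\circ B_j
\quad\text{and}\quad
p_j^{-1}(\iota_j(\DD))=\iota(\DD).
\]
Lemma~\ref{Pak}, applied to the closures of these domains, gives
$p_j=r_j\circ w$. Since the degrees of $r_1$ and $r_2$ are coprime,
the map $(r_1,r_2)$ is birational onto its image. So it identifies only
finitely many pairs of distinct points. By the description of $W$ in
Lemma~\ref{gcd}, the maps $W\circ\varphi$ and $w\circ\iota$ have the
same fibers, and hence they differ by a conformal map. In this
coordinate $q_j$ becomes the restriction of $r_j$ to
$w(\iota(\DD))=r_j^{-1}(\iota_j(\DD))$. The two cases of
Lemma~\ref{Pak} give (a) and~(b).
\end{proof}

\begin{lemma}\label{global}
Let $P_1,P_2$ be entire functions which respect $U_n$ for all
large~$n$. Then $P_j=q_j\circ W$ with surjective entire functions
$W,q_1,q_2$ such that one of the following holds:
\begin{itemize}
\item[(a)] $q_1$ and $q_2$ are polynomials with at most two critical
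values each;
\item[(b)] one of $q_1,q_2$ is $\alpha+z^a$ and the other is
$\beta+z^c\psi(z^a)$, where $\alpha,\beta\in\CC$, the integers
$a,c\geq1$ are coprime and $\psi$ is entire.
\end{itemize}
If $q_1$ and $q_2$ are both polynomials, their degrees are coprime.
\end{lemma}

\begin{proof}
Take $W,q_1,q_2$ from Lemma~\ref{gcd}. Then $W$ is locally proper, the
domains $D_n:=W(\wt U_n)$ exhaust $\CC$, and so the $q_j$ are locally
proper as well. We apply Lemma~\ref{local} with $U_n$ in place of~$U$.
This gives the last assertion. If its case (a) occurs for infinitely
many $n$, then each $q_j$ has at most two critical values and is a
polynomial by Lemma~\ref{locprop}.

Otherwise we may assume that $q_1|_{D_n}$ is the power map in case (b)
for infinitely many~$n$. Then $q_1$ has at most one critical point, so
it is a polynomial. After an affine change of $W$ we have
$q_1(z)=\alpha+z^a$. Put $\omega:=e^{2\pi i/a}$. For large $n$ of this
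kind, $z\mapsto\omega z$ generates the group of deck transformations
of $q_1|_{D_n}$. Hence $q_2(\omega z)=\tau_n(q_2(z))$ on $D_n$, where
$\tau_n$ is a conformal automorphism of $q_2(D_n)$ of order~$a$. The
$\tau_n$ extend each other, and so they define an automorphism of
$\CC$ of order~$a$. Thus
$q_2(\omega z)-\beta=\omega^c(q_2(z)-\beta)$, where $\beta:=q_2(0)$,
$1\leq c\leq a$ and $\gcd(a,c)=1$. This is~(b).
\end{proof}

\section{Proof of Theorem 3: a Euclidean algorithm}\label{proof3}
Let $X$ be as in Theorem~\ref{thm3}, with $X\cap U=\emptyset$. Since
$X$ contains a backward orbit, we have $J(f)\subset X$. Thus the $U_n$
and the domains $V$ of Lemma~\ref{small} are components of
$\CC\setminus X$. In particular,
\begin{equation}\label{loops}
\begin{minipage}{0.8\textwidth}
every disk meeting $J(f)$ contains a Jordan curve which is disjoint
from $X$ and surrounds a point of~$X$.
\end{minipage}
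\end{equation}
Let $\cS$ be the semigroup of all nonconstant entire functions $P$
with $P^{-1}(X)=X$, and let $\Sigma$ be the group of affine maps
in~$\cS$.

\begin{lemma}\label{poly}
The group $\Sigma$ is a finite group of rotations about one point. If
$q_1,q_2$ are nonconstant polynomials with $q_1^{-1}(X)=q_2^{-1}(X)$,
then $\deg q_1=\deg q_2$. In particular, all elements of
$\cS\setminus\Sigma$ are transcendental.
\end{lemma}

\begin{proof}
If $\sigma\in\Sigma$ is not a rotation, then $\sigma$ or $\sigma^{-1}$
has an orbit $(z_k)$ in $X$ with $z_k\to\infty$ and $|z_{k+1}/z_k|$
bounded. This contradicts Lemma~\ref{BRS}(b). As the commutator of two
nontrivial rotations with different centers is a nontrivial
translation, the elements of $\Sigma$ have a common center. If
$\Sigma$ were infinite, $X$ would be a union of concentric circles,
contrary to~\eqref{loops}.

Suppose that $\lambda:=\deg q_2/\deg q_1>1$. Put $Y:=\exp^{-1}(X)$ and
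let $\mu(\zeta)$ be a branch of $\log q_2(q_1^{-1}(e^\zeta))$ in a
right half-plane. Then $\mu(\zeta)\in Y$ if and only if $\zeta\in Y$.
As $\operatorname{Re}\zeta\to\infty$ we have $\mu'(\zeta)\to\lambda$
and $\operatorname{Re}\mu(\zeta)=\lambda\operatorname{Re}\zeta+O(1)$.
Fix $1<\kappa<\lambda$. There is a right half-plane $H$ with
$\mu(H)\subset H$ such that
$\mu(D(\zeta,t))\supset D(\mu(\zeta),\kappa t)$ for $\zeta\in H$ and
$0<t\leq4$. By~\eqref{loops}, some Jordan curve
$\gamma\subset H\setminus Y$ surrounds a point $\zeta_0\in Y$. For
large $k$ we have $\dist(\mu^k(\gamma),Y)\geq4$. But $\mu^k(\gamma)$
winds around $\mu^k(\zeta_0)$, so it meets the vertical line through
this point. Every point of this line is within distance $\pi$ of~$Y$.
This is a contradiction.
\end{proof}

The repeated use of Lemma~\ref{global} in the next proof is similar to
the argument for polynomials in~\cite[\S5]{Pak08}.

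\begin{lemma}\label{divide}
If $P_1,P_2\in\cS$, then $P_2=P\circ P_1$ or $P_1=P\circ P_2$ for some
$P\in\cS$.
\end{lemma}

\begin{proof}
By Lemma~\ref{proper} we may apply Lemma~\ref{global}. Since $W$ is
onto, $q_1^{-1}(X)=q_2^{-1}(X)$. It suffices to show that $q_1$ or
$q_2$ is affine. If both are polynomials, then their degrees are
coprime and, by Lemma~\ref{poly}, equal. So both are affine. We may
therefore assume that
\[
q_1(z)=\alpha+z^a\quad\text{and}\quad q_2(z)=\beta+z^c\psi(z^a),
\]
with $\psi$ transcendental. Suppose that $a\geq2$.

The set $q_1^{-1}(X)$ is invariant under $z\mapsto e^{2\pi i/a}z$.
Hence its image $X$ under $q_2$ is invariant under the rotation of
order $a$ about~$\beta$. Thus $\beta$ is the center of $\Sigma$, and
$a$ divides $s:=|\Sigma|$. Put
\[
\pi_k(z):=(z-\beta)^k,\qquad X_1:=\pi_a(X),\qquad
E(z):=(z-\alpha)^c\,\psi(z-\alpha)^a .
\]
Then $\pi_a^{-1}(X_1)=X$ and $E\circ q_1=\pi_a\circ q_2$, which gives
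$E^{-1}(X_1)=X$. So $E$ respects all $U_n$, and $E(X)=X_1$. Counting
zeros, we see that for large $n$ the degree of $E$ on $\wt U_n$ is
congruent to $c$ modulo~$a$.

We make the following observation. Let $Q$ be a polynomial with
$Q^{-1}(Q(X))=X$, of degree $d\geq2$, and suppose that all prime
factors of $d$ divide~$a$. Then Lemma~\ref{global} applies to $Q$
and~$E$. Their degrees on $\wt U_n$ are coprime for large $n$, so
their common right factor is affine. Since $E$ is transcendental, we
are in case (b), with $Q$ corresponding to the power map. Thus there
are rotations $\sigma,\tau$ of order $d$ with $Q\circ\sigma=Q$ and
$E\circ\sigma=\tau\circ E$. It follows that $\sigma\in\Sigma$, so that
$d$ divides $s$, and that $\tau(X_1)=X_1$.

Now choose a prime factor of $a$, and let $d$ be its highest power
dividing~$s$. The observation for $Q=\pi_d$ shows that $X_1$ is
invariant under a rotation of order $d$, with center $\beta_1$ say.
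Hence the observation also applies to
$Q(z)=(\pi_a(z)-\beta_1)^d$, and $ad$ divides~$s$. This contradicts
the choice of~$d$.
\end{proof}

We may assume that $0\in J(f)$. Let $\cU$ be the set of bounded
components $V$ of $\CC\setminus X$ with $0\in\wt V$. Of two different
elements of $\cU$, one lies in a hole of the other. So $\cU$ is totally
ordered if we let $V<V'$ mean that $\wt V$ is relatively compact in
$\wt{V'}$. We say that a statement holds {\em for large $V$} if it
holds for all $V\geq U_n$, for some large~$n$.

We call $P\in\cS$ {\em good at $V\in\cU$} if $0\in P(\wt V)$. Then
$P(V)\in\cU$ by Lemma~\ref{proper}, the map $P$ is good at all
$V'\geq V$, and it acts on these $V'$ as a strictly increasing map.
Every $P\in\cS$ is good at large $V$, and $P(V)$ is large if $V$ is.
For large $V$ we have
\begin{equation}\label{move}
P(V)=V\ \text{ if }P\in\Sigma,\qquad
P(V)>V\ \text{ if }P\in\cS\setminus\Sigma .
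\end{equation}
The first statement holds because $\Sigma$ is finite. The second holds
because $P(\wt V)\subset\wt V$ is impossible once $\wt V$ meets $J(P)$.

Write $P_1\preceq P_2$ if $P_2=P\circ P_1$ with $P\in\cS$. Write
$P_1\approx P_2$ if here $P\in\Sigma$, and $P_1\prec P_2$ if
$P\notin\Sigma$. By Lemma~\ref{divide} and~\eqref{move}, we have
$P_1\approx P_2$ if and only if $P_1(V)=P_2(V)$ for large $V$, and
$P_1\prec P_2$ if and only if $P_1(V)<P_2(V)$ for large~$V$. Hence
these relations are preserved by composition with elements of $\cS$ on
either side. Moreover,
\begin{equation}\label{arch}
\text{if $P\in\cS\setminus\Sigma$ and $Q\in\cS$, then $Q\prec P^j$ for
some $j$.}
\end{equation}
Indeed, for a fixed large $V$ the degree of $P^j$ on $\wt V$ is at
least $2^j$, so $P^j$ is not a right factor of $Q$ for large~$j$.

We need~\eqref{move} with a threshold that we can control.

\begin{lemma}\label{trap}
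If $P\in\cS\setminus\Sigma$ is good at $V$, then $P(V)>V$.
\end{lemma}

\begin{proof}
Otherwise $P(\wt V)\subset\wt V$. Then $\wt V$ lies in an invariant
attracting basin, parabolic basin or Siegel disk of~$P$. In each case
there is a nonconstant function $u$ on $\wt V$, harmonic outside a
discrete set, such that $P^j(z)=P^j(z')$ implies $u(z)=u(z')$. In the
superattracting case we take the Green function, and otherwise the
real part of a linearizing or Fatou coordinate. By~\eqref{arch}, every
iterate of $f$ is a right factor of some $P^j$. So $z\sim z'$ implies
$u(z)=u(z')$. Thus $\wt V\setminus\Omega$ is discrete. This
contradicts Lemma~\ref{omega}, since $0\in\wt V\cap J(f)$ and $J(f)$
is perfect.
\end{proof}

We now show that there are $h\in\cS\setminus\Sigma$ and $m,n\geq1$
with
\begin{equation}\label{goal}
f\approx h^m\quad\text{and}\quad g\approx h^n .
\end{equation}
Suppose first that $\cS\setminus\Sigma$ has a least element $h$ with
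respect to $\preceq$. By~\eqref{arch} there is $m$ with
$h^m\preceq f\prec h^{m+1}$. Then $f=P\circ h^m$ with $P\prec h$, so
that $P\in\Sigma$. The same applies to $g$, and~\eqref{goal} holds.

Suppose now that there is no least element. Then H\"older's classical
argument for ordered semigroups shows that
\begin{equation}\label{commute}
P_1\circ P_2\approx P_2\circ P_1\quad\text{for all }P_1,P_2\in\cS .
\end{equation}
For assume that $P_2\circ P_1=P\circ P_1\circ P_2$ with
$P\in\cS\setminus\Sigma$. As $P$ is not a least element, it is the
composition of two elements of $\cS\setminus\Sigma$. The smaller one,
say $Z$, satisfies $Z^2\preceq P$. Choose $m_j\geq0$ with
$Z^{m_j}\preceq P_j\prec Z^{m_j+1}$. Then
\[
P_2\circ P_1\prec Z^{m_1+m_2+2}\preceq P\circ P_1\circ P_2,
\]
which is absurd.

Let $a_0\preceq b_0$ be the functions $f$ and $g$ in a suitable order.
Given $a_k\preceq b_k$ in $\cS\setminus\Sigma$, write
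$b_k=c_k\circ a_k$. If $c_k\in\Sigma$, we stop. Otherwise let
$a_{k+1}\preceq b_{k+1}$ be the functions $a_k$ and $c_k$ in a suitable
order. If the process stops at step $k$, then backward induction
gives~\eqref{goal} with $h=a_k$.

Assume that it never stops. Put $\Phi_0:=\mathrm{id}$ and
$\Phi_{k+1}:=a_k\circ\Phi_k$. By~\eqref{commute} we have
$a_{k+1}\circ b_{k+1}\approx b_k$, and so by induction
\begin{equation}\label{budget}
a_k\circ b_k\circ\Phi_k=\sigma_k\circ f\circ g
\quad\text{with }\sigma_k\in\Sigma .
\end{equation}
Choose $V_0\in\cU$ at which $f$ and $g$ are good, and put
$V_k:=\Phi_k(V_0)$. Then $V_k\in\cU$, and $a_k$ and $b_k$ are good
at~$V_k$. Indeed, if this holds for $k$, then $V_{k+1}=a_k(V_k)>V_k$
by Lemma~\ref{trap}, so $a_k$ is good at $V_{k+1}$. So is $c_k$,
because $c_k(\wt V_{k+1})=b_k(\wt V_k)$ contains~$0$.

Now fix $V>V_0$. Then $\Phi_k(V)>V_k$, so $a_k$ and $b_k$ are good at
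$\Phi_k(V)$. By Lemma~\ref{trap} the components $\Phi_k(V)$ are
strictly increasing, and hence pairwise disjoint. Lemma~\ref{trap}
and~\eqref{budget} also give
$\Phi_k(\wt V)\subset\sigma_k(f(g(\wt V)))$. Thus the $\Phi_k$ are
uniformly bounded on $\wt V$, and a subsequence converges there to a
holomorphic function~$\Phi$. Since $\wt V_0$ is relatively compact in
$\wt V$ and $\Phi_k(\wt V_0)\supset\wt V_0$, the limit is not
constant. Let $z\in V$. By Hurwitz's theorem, $\Phi(z)\in\Phi_k(V)$
for infinitely many~$k$. This contradiction proves~\eqref{goal}.

Finally, we move the center of $\Sigma$ to the origin by a translation.
Then $\Sigma$ is generated by $\sigma(z)=e^{2\pi i/s}z$. Since
$h\circ\sigma\approx h$, we have $h\circ\sigma=\sigma^r\circ h$ for
some $r$ with $0\leq r<s$. Thus $h(z)=z^r\psi(z^s)$,
and~\eqref{goal} becomes~\eqref{related}. Theorem~\ref{thm3} is
proved.

\section{Proof of Theorem 1: $f$ and $g$ have a common invariant set}
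\label{proof1}
Let $U$ be a multiply connected component of both $F(f)$ and $F(g)$.
The results of \S\ref{lemmas}--\S\ref{factors} then apply to $g$ and
the domains $g^n(U)$ as well. We shall show that every iterate of $g$
is a right factor of an iterate of~$f$. First we deal with the power
maps which occur in Lemma~\ref{global}.

\begin{lemma}\label{roots}
There exists $j\in\NN$ with the following property. If $k,a\in\NN$,
$\alpha\in\CC$ and $g^{j+k}(z)=\alpha+Y(z)^a$ with $Y$ entire, then
$g^k$ is a right factor of~$Y$.
\end{lemma}

\begin{proof}
For $a=1$ there is nothing to prove. If $g^n-\alpha$ is the $a$-th
power of an entire function, where $a\geq2$, then the same holds for
all later iterates, and $\alpha$ is a totally ramified value for them.
By Lemma~\ref{locprop}, at most one value $\alpha$ occurs in this way.
Assume that there is one, and let $e_n$ be the greatest common divisor
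of the orders of the zeros of $g^n-\alpha$. Then $e_n$ divides
$e_{n+1}$.

By Nevanlinna's second fundamental theorem, at most two values have
only finitely many simple preimages under~$g$. Avoiding these values,
we choose $z_1$ with $g(z_1)=\alpha$, and then points $z_n$ with
$g(z_{n+1})=z_n$ and $g'(z_{n+1})\neq0$. The order of the zero of
$g^n-\alpha$ at $z_n$ does not depend on~$n$. So $(e_n)$ is bounded,
and there is $j$ with $e_n=e_j$ for $n\geq j$. In the situation of the
lemma, $a$ divides $e_{j+k}=e_j$. Hence $g^j(z)=\alpha+Z(z)^a$ with
$Z$ entire, and $Y$ is a constant multiple of $Z\circ g^k$.
\end{proof}

Fix $k\in\NN$ and let $j$ be as in Lemma~\ref{roots}. A nonconstant
entire function has only finitely many critical points in~$\wt U$. So
by~\eqref{critval} we can choose $m$ such that $g^m$ has four critical
points in $\wt U$ which are not critical for $g^{j+k}$ and have
distinct critical values. We then choose $n$ such that $f^n$ has three
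critical points in $\wt U$ which are not critical for $g^m$ and have
distinct critical values.

Write $g^m=q_1\circ W$ and $f^n=q_2\circ W$ as in Lemma~\ref{gcd}.
Both $g^m$ and $f^n$ respect $U$, so Lemma~\ref{local} applies. The
three critical points of $f^n$ are not critical for~$W$. Hence the
restriction of $q_2$ to $W(\wt U)$ has at least three critical values.
We are therefore in case (b), and $q_1$ is the power map. In
particular, $q_1$ has at most one critical point in $W(\wt U)$. It
follows that at least three of the four critical points of $g^m$ are
critical points of~$W$. They have distinct images under $W$, and they
are not critical for $g^{j+k}$.

The functions $g^{j+k}$ and $W$ are right factors of iterates of $g$,
so they respect all the domains $g^l(U)$. Lemma~\ref{global}, with $g$
in place of $f$, gives
\[
g^{j+k}=p_1\circ Y\quad\text{and}\quad W=p_2\circ Y .
\]
By what we have just shown, $p_2$ has at least three critical values.
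Hence $p_1(z)=\alpha+z^a$. By Lemma~\ref{roots}, the function $g^k$ is
a right factor of $Y$, and thus of $W$ and of~$f^n$.

By symmetry, every iterate of $f$ is also a right factor of an iterate
of~$g$. Consequently $z\sim z'$ holds if and only if $g^k(z)=g^k(z')$
for some~$k$. So $z\sim z'$ is equivalent to $g(z)\sim g(z')$, as well
as to $f(z)\sim f(z')$. By Lemma~\ref{omega}, the closed set
$X:=\CC\setminus\Omega$ satisfies $f^{-1}(X)=g^{-1}(X)=X$. It contains
$J(f)$ and is disjoint from~$U$. Theorem~\ref{thm3} now shows that $f$
and $g$ are related, and Theorem~\ref{thm1} is proved.

\section{Proof of Theorem 2: functions with the same Julia set}
\label{proof2}
Since $J(f)\cup\{\infty\}$ is disconnected, $F(f)$ has a multiply
connected component. We use the known identities
$J(f)=\partial I(f)$ from~\cite{Ere89}, and $J(f)=\partial A(f)$ and
$A(f^m)=A(f)$ from~\cite{Ber99,Rip12}.

If~\eqref{related} holds, then $f^k$ is $h^{mk}$ multiplied by an
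$s$-th root of unity. So $f$ has the same Julia set, escaping set and
fast escaping set as $h^m$, and hence as~$h$. The same is true of~$g$.
Thus (a) implies all the other statements. Each of (e) and (f) implies
(b), and (b) implies~(c). Suppose that (c) holds. By
Lemma~\ref{small}, the set $N$ contains the closure of a multiply
connected component $V$ of $F(f)$. Then $V\subset F(g)$ and
$\partial V\subset J(g)$. So $V$ is a component of $F(g)$, and (a)
follows from Theorem~\ref{thm1}. Finally, (d) implies (a) by
Theorem~\ref{thm3} with $X=J(f)$. This proves Theorem~\ref{thm2}.

\begin{rem}
A multiply connected domain $U$ is a Fatou component of at most
countably many transcendental entire functions. Indeed, let $f$ be one
of them. By Theorem~\ref{thm1}, any other one satisfies
$g\circ f=(\sigma\circ f)\circ g$, where $\sigma$ is a rotation
preserving $J(f)$. By Lemma~\ref{poly} with $X=J(f)$, there are only
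finitely many such~$\sigma$. For each of them the equation has at most
countably many entire solutions $g$, by a theorem of Bergweiler and
Hinkkanen~\cite{Ber99}.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Bak76} I. N. Baker, An entire function which has wandering
domains, J. Austral. Math. Soc. Ser. A 22 (1976), 173--176.
\bibitem{Bak84} I. N. Baker, Wandering domains in the iteration of
entire functions, Proc. London Math. Soc. (3) 49 (1984), 563--576.
\bibitem{Bak87} I. N. Baker and A. Eremenko, A problem on Julia sets,
Ann. Acad. Sci. Fenn. Ser. A I Math. 12 (1987), 229--236.
\bibitem{Bea92} A. F. Beardon, Polynomials with identical Julia sets,
Complex Variables Theory Appl. 17 (1992), 195--200.
\bibitem{Ben16} A. M. Benini, P. J. Rippon and G. M. Stallard,
Permutable entire functions and multiply connected wandering domains,
Adv. Math. 287 (2016), 451--462.
\bibitem{Ber93} W. Bergweiler, Iteration of meromorphic functions,
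Bull. Amer. Math. Soc. (N.S.) 29 (1993), 151--188.
\bibitem{Ber00} W. Bergweiler, The role of the Ahlfors five islands
theorem in complex dynamics, Conform. Geom. Dyn. 4 (2000), 22--34.
\bibitem{Ber11} W. Bergweiler, An entire function with simply and
multiply connected wandering domains, Pure Appl. Math. Q. 7 (2011),
107--120.
\bibitem{Ber99} W. Bergweiler and A. Hinkkanen, On semiconjugation of
entire functions, Math. Proc. Cambridge Philos. Soc. 126 (1999),
565--574.
\bibitem{Ber13} W. Bergweiler, P. J. Rippon and G. M. Stallard,
Multiply connected wandering domains of entire functions, Proc. London
Math. Soc. (3) 107 (2013), 1261--1301.
\bibitem{Bis18} C. J. Bishop, A transcendental Julia set of
dimension~1, Invent. Math. 212 (2018), 407--460.
\bibitem{Boc21} L. Boc Thaler, On the geometry of simply connected
wandering domains, Bull. London Math. Soc. 53 (2021), 1663--1673.
\bibitem{Dom97} P. Dom\'{\i}nguez, Connectedness properties of Julia
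sets of transcendental entire functions, Complex Variables Theory
Appl. 32 (1997), 199--215.
\bibitem{Ere89} A. Eremenko, On the iteration of entire functions, in:
Dynamical systems and ergodic theory, Banach Center Publ. 23, Warsaw,
1989, 339--345.
\bibitem{Ere96} A. Eremenko and L. A. Rubel, The arithmetic of entire
functions under composition, Adv. Math. 124 (1996), 334--354.
\bibitem{Ghy01} \'E. Ghys, Groups acting on the circle, Enseign. Math.
(2) 47 (2001), 329--407.
\bibitem{Kis98} M. Kisaka, On the connectivity of Julia sets of
transcendental entire functions, Ergodic Theory Dynam. Systems 18
(1998), 189--205.
\bibitem{Kis99} M. Kisaka, Euclidean isometries of Julia sets of
entire functions, RIMS K\^oky\^uroku 1087 (1999).
\bibitem{Kis08} M. Kisaka and M. Shishikura, On multiply connected
wandering domains of entire functions, in: Transcendental dynamics and
complex analysis, London Math. Soc. Lecture Note Ser. 348, Cambridge,
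2008, 217--250.
\bibitem{Lev97} G. Levin and F. Przytycki, When do two rational
functions have the same Julia set?, Proc. Amer. Math. Soc. 125 (1997),
2179--2190.
\bibitem{Ng13} T. W. Ng and M.-X. Wang, Ritt's theory on the unit
disk, Forum Math. 25 (2013), 821--851.
\bibitem{Pak08} F. Pakovich, On polynomials sharing preimages of
compact sets, and related questions, Geom. Funct. Anal. 18 (2008),
163--183.
\bibitem{Rip12} P. J. Rippon and G. M. Stallard, Fast escaping points
of entire functions, Proc. London Math. Soc. (3) 105 (2012), 787--820.
\bibitem{Rit22} J. F. Ritt, Prime and composite polynomials, Trans.
Amer. Math. Soc. 23 (1922), 51--66.
\bibitem{Sch95} W. Schmidt and N. Steinmetz, The polynomials
associated with a Julia set, Bull. London Math. Soc. 27 (1995),
239--241.
\bibitem{Why42} G. T. Whyburn, Analytic topology, Amer. Math. Soc.
Colloq. Publ. 28, New York, 1942.
\end{thebibliography}
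\end{document}
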